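# Pulling Apart 2–spheres in Closed Simply Connected 4–manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A necessary and sufficient algebraic condition is given for $m$ homology classes in a closed simply connected 4–manifold to be represented by 2–spheres with pairwise disjoint images. For pairwise orthogonal classes the condition holds if the index of their span in its saturation is prime to $m!$, and it always holds after the classes are multiplied by a constant depending only on $m$. For linearly independent classes it is decidable. In general, however, the problem is shown to contain Hilbert's tenth problem over the rationals. By the recent Diophantine definition of $\mathbb Z$ in $\mathbb Q$, pulling apart 2–spheres is therefore undecidable in a fixed connected sum of $\mathbb{CP}^2$ with copies of $S^2\times S^2$.

2020 Mathematics Subject Classification: Primary 57K40; Secondary 57K10, 11U05.

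Keywords and Phrases: 2–sphere, 4–manifold, disjoint immersion, Milnor group, string link, undecidability.

## 1 Introduction

Let $X$ be a closed, oriented, simply connected 4–manifold, and put $H=H_2(X)\cong\pi_2X$. We ask when a collection $A=(A_1,\dots,A_m)$ of classes in $H$ can be *pulled apart*, that is, represented by maps $S^2\to X$ with pairwise disjoint images. Such a collection must be *orthogonal*: $A_i\cdot A_j=0$ for $i\ne j$. The squares $A_i\cdot A_i$ are unrestricted.

Orthogonality suffices for two spheres, by Kobayashi [Ko], and for any number of spheres with algebraic duals, by Casson [Ca]. Three spheres were treated by Matsumoto [Ma] and Yamasaki [Y], and for arbitrary fundamental groups in [ST1]. Schneiderman and Teichner [ST2] built an obstruction theory for any number of spheres out of non-repeating Whitney towers. They used it to pull apart parallel copies of a sphere of square zero, and to solve the problem after stabilization by $S^2\times S^2$. Without stabilization they found that the indeterminacies of their invariants are non-linear and lead to quadratic Diophantine equations. They left open the problem of finding necessary and sufficient conditions for four or more spheres.

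This paper gives such a condition for closed simply connected manifolds. Its main consequences need no further terminology, so we state them first.

### Pulling apart orthogonal classes

The *index* of $A$ is the order of the torsion subgroup of $H/\langle A_1,\dots,A_m\rangle$.

**Theorem 1.** *Let $A$ be an orthogonal collection of $m$ classes in $X$.*

1. *If the index of $A$ has no prime factor $\le m$, then $A$ can be pulled apart.*
2. *There is an integer $N>0$, depending only on $m$, such that $(NA_1,\dots,NA_m)$ can be pulled apart.*

For these manifolds, Casson's lemma is the case of linearly independent classes of index $1$. The theorem on parallel copies [ST2, Thm. 1] follows by taking copies of a primitive class and composing with self-maps of $S^2$. Some hypothesis on the index is needed: Section 5.2 gives seven orthogonal classes of index $8$ that cannot be pulled apart.

### Deciding whether 2–spheres can be pulled apart

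**Theorem 2.** *There is an algorithm which, given the intersection form of $X$ and linearly independent classes $A_1,\dots,A_m$, decides whether they can be pulled apart.*

This settles the problem in definite manifolds, where non-zero orthogonal classes are independent. Linear relations among classes of square zero change the situation. For $P\in\mathbb Z[\tau,\mathbf y]$, let $\mathcal E_P$ be the set of integers $\tau$ for which $P(\tau,\mathbf y)=0$ has a rational solution $\mathbf y$.

**Theorem 3.** *For every $P$ there are finitely many triples $(X,A,A')$ with the following properties. Each $X$ is a connected sum of $\mathbb{CP}^2$ with copies of $S^2\times S^2$, and the collections $A+\tau A'$ are orthogonal for all $\tau\in\mathbb Z$. An integer $\tau$ lies in $\mathcal E_P$ if and only if $A+\tau A'$ can be pulled apart for at least one of the triples.*

Following the negative solution of Hilbert's tenth problem over $\mathbb Q$ announced in [O], it has been shown that every recursively enumerable set of integers has the form $\mathcal E_P$. See Bhargava and Burungale [BB, Thm. A and Sec. 1], and also [Su]. These recent preprints are used only for the next statement, which follows because a finite union of decidable sets is decidable.

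**Corollary 4.** *There are a manifold $X=\mathbb{CP}^2\#k(S^2\times S^2)$ and collections $A,A'$ in $X$ such that no algorithm decides, given $\tau\in\mathbb Z$, whether $A+\tau A'$ can be pulled apart.* □

So however the intersection relations sought in [ST2, Conj. 15] are formulated, a complete obstruction theory cannot be evaluated by an algorithm, even in this one manifold.

**Remark 5.** As in [ST2], the category is irrelevant, since a connected topological 4–manifold is smoothable away from a point [FQ]. Maps of surfaces are taken to be generic immersions.

### 1.1 The obstruction as a critical value

A framed string link $T$ has a *logarithm* $t(T)$, which records its Milnor invariants as a rational series of unitrivalent trees (Section 2). Fix a basis $\{h_\alpha\}$ of $H$, and consider string links $T=U\cup L$ with a strand $U_i$ for each $A_i$ and a strand $L_\alpha$ for each $h_\alpha$. Label the corresponding leaves by variables $Y_i$ and $M_\alpha$, and put
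$$\mathbf A=\sum A_i\otimes Y_i,\qquad M=\sum h_\alpha\otimes M_\alpha .$$
Write $\langle\,,\rangle$ for the operation of joining two rooted trees at their roots, combined with the intersection form on coefficients in $H$. Call $T$ *admissible* for $A$ if
$$t(T)=\tfrac12\langle M,M\rangle+\langle M,\mathbf A\rangle+\text{(trees with at least three leaves)}\tag{1}$$
and $t(T)|_{M=0}$ has no terms with at most $m$ leaves.

Since the intersection form is unimodular, $t(T)$ has a unique critical point as a formal function of $M$. Let $v(T)$ be the non-repeating part of the critical value. It lies in $\bigoplus_n\Lambda_n(m)\otimes\mathbb Q$, where $\Lambda_n(m)$ is the target of the order $n$ invariant of [ST2].

**Theorem 6.** *$A$ can be pulled apart if and only if $v(T)=0$ for some admissible $T$. In particular, the answer depends only on the intersection form and the classes $A_i$.*

The criterion is algebraic, because the Milnor invariants of string links were characterized by Habegger and Lin [HL]. Encoding them by trees is due to Habegger and Masbaum [HM]. The use of a critical value is modeled on the tree part of the Århus integral, which Moffatt [Mo] related to Milnor invariants in homology spheres. Our proofs do not use either the Kontsevich or the Århus integral.

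### 1.2 Where the Diophantine equations come from

For orthogonal $A$, the first two terms of (1) alone give $v=0$. So any obstruction comes from the congruences that logarithms of string links must satisfy. This is the source of Theorems 1 and 2.

For the same reason, the quadratic equations attached to $A$ always have the trivial rational solution. Quadratic equations are a familiar route to undecidability in topology, as in [CKMVW], but here they are homogeneous. To prove Theorem 3 we exclude the trivial solution by a parity condition, which comes from the seven-sphere example. This is why rational rather than integral points appear.

Our examples use only the prime $2$. We do not know which odd primes must be excluded in Theorem 1(1), or whether $N$ in Theorem 1(2) can be independent of $m$.

## 2 String links and trees

### 2.1 Milnor groups

Let $\mathcal M$ be the free Milnor group on $x_1,\dots,x_m$, in which each $x_i$ commutes with its conjugates [M]. It is nilpotent of class $m$. Let $\mathsf{RL}$ be the reduced free Lie ring on $Y_1,\dots,Y_m$, in which brackets with a repeated generator vanish. Put $\mathfrak r=\mathsf{RL}\otimes\mathbb Q$, and let $\mathfrak a_i\subset\mathfrak r$ be the abelian ideal generated by $Y_i$.

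The Magnus expansion $x_i\mapsto e^{Y_i}$ embeds $\mathcal M$ in $\exp\mathfrak r$, and $\mathcal M\cap\exp\mathfrak a_i$ is the normal closure of $x_i$. For $g\in\mathcal M$ the leading term of $\log g$ lies in $\mathsf{RL}$. For sufficiently divisible $N$ we have [Se, Ch. 6]
$$\exp(N\cdot\mathsf{RL})\subset\mathcal M\subset\exp(\tfrac1N\mathsf{RL}).\tag{2}$$
Sending each $Y_i$ to one of its conjugates defines an automorphism of $\mathfrak r$, which we call *conjugating*.

We use the following standard fact repeatedly (see [Ca, FT]). The fundamental group of the complement of $m$ disjoint connected surfaces in a compact simply connected 4–manifold is normally generated by meridians. Finitely many finger moves of the surfaces on themselves turn it into a quotient of $\mathcal M$. These moves can avoid any given surface in the complement.

### 2.2 Trees

Let $\mathfrak f$ be the completed free Lie algebra over $\mathbb Q$ on $Z_1,\dots,Z_k$. Consider rational series of unitrivalent trees with leaves labeled by the $Z_s$, modulo the AS and IHX relations. A tree of *order* $n$ has $n+2$ leaves, and $t_n$ denotes the order $n$ part of a series $t$. Integer combinations of trees are called *integral*.

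Let $\partial_st\in\mathfrak f$ be the sum over all ways of turning a leaf $Z_s$ into a root. The map $t\mapsto(\partial_st)$ is an isomorphism onto the space of tuples $(\ell_s)$ with $\sum[Z_s,\ell_s]=0$ [Dr, HM]. In order $n$ its inverse is $\frac1{n+2}\sum\langle Z_s,\ell_s\rangle$.

Trees labeled by $Y_1,\dots,Y_m$, modulo those with a repeated label, form the space $\Lambda=\bigoplus_{n\le m-2}\Lambda_n(m)\otimes\mathbb Q$. There is an induced pairing $\mathfrak r\times\mathfrak r\to\Lambda$. An element $v\in\Lambda$ is zero, or integral, exactly when all $\partial_iv\in\mathfrak r/\mathfrak a_i$ are [ST2, Sec. 4.2].

### 2.3 The logarithm of a string link

Let $F$ be the free group on meridians $z_1,\dots,z_k$ of a framed string link $T$, with lower central series $F_{(q)}$. The framed longitudes $\lambda_s$ are defined in every nilpotent quotient of $F$. The Artin automorphism $T_*\colon z_s\mapsto\lambda_s^{-1}z_s\lambda_s$ fixes $z_1\cdots z_k$. Conversely, elements $\lambda_s\in F/F_{(q)}$ are the longitudes of a framed string link whenever $\prod\lambda_s^{-1}z_s\lambda_s=\prod z_s$ in $F/F_{(q+1)}$ [HL, Thm. 1.1].

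Embed $F$ in $\exp\mathfrak f$ by a *special expansion* [AT, Mas]:
$$z_s=u_s^{-1}e^{Z_s}u_s,\qquad z_1\cdots z_k=e^{Z_1+\dots+Z_k},\qquad u_s\in\exp\mathfrak f.$$
The $u_s$ are found degree by degree: write the lowest error in the second equation as $\sum[Z_s,\epsilon_s]$, and correct $u_s$ by $e^{-\epsilon_s}$.

The tuples $\nu=(\nu_s)$ in $\exp\mathfrak f$ for which $\nu_*\colon Z_s\mapsto\nu_s^{-1}Z_s\nu_s$ fixes $\sum Z_s$ form a pro-unipotent group, with product $(\nu\nu')_s=\nu_s\,\nu_*(\nu'_s)$. By Section 2.2 its Lie algebra is the space of series of trees. A string link determines the tuple
$$\nu_s=u_s\,\lambda_s\,T_*(u_s)^{-1},$$
which is multiplicative under stacking and satisfies $\nu_*=T_*$. Define $t(T)=\log\nu$.

The order $0$ part of $t(T)$ is $\frac12\sum\operatorname{lk}(s,s')\langle Z_s,Z_{s'}\rangle$, with framings on the diagonal. Deleting strands sets their variables to zero. The terms with at most $q$ leaves vanish exactly when all $\lambda_s$ lie in $F_{(q)}$.

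Suppose the strands form two consecutive blocks, whose variables have sums $Z'$ and $Z''$. We may take $u_s$ to be a choice for its own block, multiplied on the right by the corresponding member of a choice for the two variables $Z',Z''$. A split union fixes $Z'$ and $Z''$, so with this choice $t(T'\sqcup T'')=t(T')+t(T'')$. For $T=U\cup L$ we apply this twice, with blocks $U$, $L_1$ and $L\smallsetminus L_1$.

**Lemma 7.** *Let $\psi$ be a homomorphism from $\mathfrak f$ to a nilpotent Lie algebra, and let $\mathfrak b_s$ be ideals of the target with $[\mathfrak b_s,\psi Z_s]=0$. Put $t=t(T)$. Then $\psi(\lambda_s)\in\exp\mathfrak b_s$ for all $s$ if and only if $\psi(\partial_st)\in\mathfrak b_s$ for all $s$. In that case*
$$\psi(\lambda_s)=\psi(u_s)^{-1}\,e^{\psi(\partial_st)}\,\psi(u_s).$$

*Proof:* If all $\psi(\lambda_s)$, or all $\psi(\nu_s)$, lie in the groups $\exp\mathfrak b_s$, then $\psi T_*=\psi$, and so $\psi(\nu_s)=\psi(u_s\lambda_su_s^{-1})$. Hence these two conditions are equivalent. When they hold, $\psi((\nu^e)_s)=\psi(\nu_s)^e$ for all integers $e\ge0$. Both sides are polynomial in $e$, and differentiating at $0$ gives $\psi(\partial_st)=\log\psi(\nu_s)$.

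Conversely, if all $\psi(\partial_st)\in\mathfrak b_s$, then $\psi$ kills the image of the derivation $Z_s\mapsto[Z_s,\partial_st]$. So $\psi\circ(\nu^e)_*=\psi$ for all $e\in\mathbb Q$. Therefore $e\mapsto\psi((\nu^e)_s)$ is the one-parameter subgroup generated by $\psi(\partial_st)$. □

### 2.4 Denominators

**Lemma 8.** *For each $q\ge2$ there is a computable power $D=D(q)$ of $q!$ such that the following hold for every string link $T$, with any number of strands, modulo trees with more than $q$ leaves.*

1. *$D\,t(T)$ is integral.*
2. *For each integral $\theta$ of order $n$ there is a string link $T_\theta$ such that, for every integer $e\ge0$,*
$$t(T\,T_\theta^e)=t(T)+e\theta+\tfrac eD\theta'$$
*with $\theta'$ integral and of order greater than $n$. If $\theta|_{M=0}=0$, one can arrange $t(T_\theta)|_{M=0}=0$.*
3. *For each integral $\theta$, the series $t(T)+D\theta$ is the logarithm of a string link.*

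*Proof:* Call denominators *bounded* if they divide a computable power of $q!$ that depends only on $q$. Through degree $q-1$ the $u_s$ have bounded denominators by construction. So do the changes of variables between the $Z_s$ and the $z_s-1$. The longitudes are integer series in the $z_s-1$, so the $\nu_s$ have bounded denominators through degree $q-1$.

This applies to every power $T^e$. The relevant coefficients of $\nu^e$ are polynomials of degree less than $q$ in $e$, so their derivatives at $0$ have bounded denominators. The inversion formula of Section 2.2 now gives (1).

By [HL] there is a $T_\theta$ whose longitudes have leading terms $\partial_s\theta$. Its logarithm begins with $\theta$. The formula in (2) follows from (1) and the Baker–Campbell–Hausdorff formula, after enlarging $D$. For the last assertion, multiply $T_\theta$ by the concordance inverse of its sublink $U$, extended by trivial strands.

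Using (2), we can add $D^q\theta$ to $t(T)$ one order at a time, since the remaining error loses at most one factor $D$ at each step. Replacing $D$ by $D^q$ gives (3). □

## 3 Proof of Theorem 6

We may assume that $m\ge2$ and $H\ne0$. Admissibility means that $L$ has linking matrix $(h_\alpha\cdot h_\beta)$, that $\operatorname{lk}(U_i,L_\alpha)=A_i\cdot h_\alpha$, and that the longitudes of the sublink $U$ lie in the $m$th lower central subgroup. Write $x_i,\mu_\alpha$ for the meridians and $\lambda_i,\lambda_\alpha$ for the longitudes of $T$.

Step (i) expresses the condition $v(T)=0$ in terms of longitudes. Steps (ii) and (iii) relate that condition to disjoint spheres.

**Step (i).** The equations $\partial_\alpha t=0$ read $M=-\mathbf A+(\text{higher terms})$, so they have a unique solution in Lie series in the $Y_i$. Let $\psi\colon\mathfrak f\to\mathfrak r$ substitute this solution for $M$ and fix the $Y_i$. By the chain rule, $\psi(\partial_it)$ is the image of the $i$th derivative of the critical value. In particular
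$$\partial_iv\equiv\psi(\partial_it)\pmod{\mathfrak a_i}.$$

The exponent matrix of the $\mu_\beta$ in the $\lambda_\alpha$ is unimodular. By induction on the nilpotency class, any choice of images for the $x_i$ in a nilpotent group therefore extends uniquely to a homomorphism on $F$ that kills all $\lambda_\alpha$. Let $\phi\colon F\to\mathcal M$ be the extension of $x_i\mapsto x_i$. We claim that
$$v(T)=0\iff\phi(\lambda_i)\in\exp\mathfrak a_i\ \text{ for all }i.\tag{3}$$

Apply Lemma 7 with $\mathfrak b_i=\mathfrak a_i$ and $\mathfrak b_\alpha=0$. If $v=0$, then $\psi$ kills the $\lambda_\alpha$ and sends $\lambda_i$ into $\exp\mathfrak a_i$. By uniqueness, $\psi$ is $\phi$ followed by a conjugating automorphism, which gives the right side of (3). Conversely, assume the right side. Extend $\phi$ to $\mathfrak f$, and compose with a conjugating automorphism so that the $Y_i$ are fixed. By Lemma 7 the result kills all $\partial_\alpha t$, so it equals $\psi$, and all $\partial_iv$ vanish.

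This argument gives two further facts.

* **(F1)** *The lowest-order term of $v(T)$ is integral.* If $v$ starts in order $n$, work modulo degrees greater than $n+1$, and enlarge $\mathfrak b_i$ by all terms of degree $n+1$. Lemma 7 then identifies $\partial_iv_n$ with the degree $n+1$ term of $\log\phi(\lambda_i)$ modulo $\mathfrak a_i$, and shows that the lower terms vanish.
* **(F2)** *If $v(T)=0$, then $\phi(\lambda_i)\equiv x_i^{-A_i\cdot A_i}$ modulo $\mathcal M_{(3)}$.* Repeating trees of order $1$ vanish over $\mathbb Q$. So the full critical value is $-\frac12\sum(A_i\cdot A_i)\langle Y_i,Y_i\rangle$ plus terms of order at least $2$. Now use the formula in Lemma 7.

**Step (ii).** Suppose $T$ is admissible and $v(T)=0$. Let $\hat U\cup\hat L\subset S^3$ be its closure. By [M], $\hat U$ is link-homotopically trivial, so it bounds disjoint immersed disks in $B^4$. Attach 2–handles along $\hat L$ to obtain $X_L$. Its boundary is a homology sphere $\Sigma$, which bounds a contractible topological manifold $\Delta$ [FQ].

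Suppose that $\hat U_1,\dots,\hat U_{i-1}$ bound disjoint disks in $\Delta$. After finger moves, the group $\Gamma$ of their complement is a quotient of $\mathcal M$ in which $x_i=1$. The map $F\to\Gamma$ kills the $\lambda_\alpha$, so by uniqueness it factors through $\phi$. By (3) it kills $\lambda_i$, so $\hat U_i$ bounds a disk in the complement. By induction we obtain $m$ disjoint spheres in $X_L\cup\Delta$. Their intersection numbers with the handle basis are $A_i\cdot h_\alpha$.

By Freedman's classification [FQ, Thm. 10.1], there is a homeomorphism $X_L\cup\Delta\cong X$ matching the bases, provided the Kirby–Siebenmann invariants agree. For even forms this is automatic. For odd forms, tying a local trefoil in a component of the characteristic sublink changes the Rochlin invariant of $\Sigma$, and hence the Kirby–Siebenmann invariant. It does not change $t(T)$. So $A$ can be pulled apart.

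**Step (iii).** Suppose $A$ is represented by disjoint spheres. As in Step (ii), write $X=X_L\cup\Delta$ for a framed link realizing the chosen basis. After an isotopy, the spheres meet $X_L$ only in parallel copies of cocores, and each sphere meets it at least once. They intersect $\Delta$ in disjoint immersed connected planar surfaces. The boundary circles are meridians of the attaching link, and form an unlink in $S^3$.

Suppose one planar surface has two boundary circles. Join them by an arc in that surface avoiding the double points. After finger moves, the group of the complement of the surfaces in $\Delta$ is generated by meridians in $\Sigma$. So a push-off of the arc is homotopic in this complement, rel endpoints, to an arc in $\Sigma$. We may take the new arc to be embedded and to miss the surgery solid tori.

Cut the surface along the first arc, and glue in two parallel copies of the homotopy. This creates only self-intersections, and replaces the two boundary circles by a band sum. Repeating the process gives disjoint disks in $\Delta$. Their boundary $\hat U$ is a fusion of an unlink, so it is slice in $S^3$ and has vanishing Milnor invariants. Suitably oriented, it has linking numbers $A_i\cdot h_\alpha$ with the attaching link. Cutting the whole link open gives an admissible $T$.

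After further finger moves, the group $\Gamma$ of the complement of the disks is $\mathcal M/K$. By duality, the first homology of this complement is freely generated by the meridians, and its second homology is generated by the Clifford tori of the double points. Each torus carries two conjugates of one $x_i$, so its class lifts to $H_2(\mathcal M)$. Hence $H_2(\mathcal M)\to H_2(\Gamma)$ is onto.

The five-term exact sequence gives $K=[\mathcal M,K]$, so $K=1$ (compare [FT]). The map $F\to\Gamma=\mathcal M$ is then $\phi$. The $i$th disk shows that $\phi(\lambda_i)$ lies in the normal closure of $x_i$. By (3), $v(T)=0$. □

## 4 Proofs of Theorems 1 and 2

### 4.1 Linearly independent classes

Let $A$ be orthogonal and linearly independent, with $m\ge2$ and index $d$. By unimodularity the cokernel of $H\to\mathbb Z^m$, $h\mapsto(h\cdot A_i)$, has order $d$. So there are classes $A_i^*$ with $A_i^*\cdot A_j=d\,\delta_{ij}$.

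Only trees with at most $m$ leaves affect $v$. We discard the others and put $D=D(m)$. Write $t=t_0+t_+$, where
$$t_0=\tfrac12\langle M+\mathbf A,M+\mathbf A\rangle-\tfrac12\langle\mathbf A,\mathbf A\rangle .$$
Solving for the critical point by iteration shows that $2v$ is a polynomial in $t_+$ with integer coefficients, of degree less than $m$ and without constant term. Adding a term $\theta$ of order $n\ge1$ to $t$ changes $v$ by $\theta|_{M=-\mathbf A}$ and terms of higher order.

Congruences modulo powers of $d$ are taken in the ring of rationals with denominators prime to $d$. Choose $c\ge1$ such that $2dD^m$ divides $d^c$ in this ring.

**Lemma 9.** *$A$ can be pulled apart if and only if $v(T)\equiv0\pmod{d^{cm}}$ for some admissible $T$.*

*Proof:* Necessity follows from Theorem 6. For sufficiency, suppose that $v(T)\equiv0\pmod{d^K}$ with $K\ge c$, and that $v(T)$ starts in order $n\ge1$. By (F1), $v_n=d^K\sum\langle Y_i,\rho_i\rangle$ for integral Lie polynomials $\rho_i$. Put
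$$\theta=\Big\langle M,\sum A_i^*\otimes\rho_i\Big\rangle,\qquad e=d^{K-1},$$
and replace $T$ by the admissible string link $T\,T_\theta^e$ of Lemma 8(2). Since $e\,\theta|_{M=-\mathbf A}=-v_n$, the new value of $v$ starts in higher order. It differs from the old value by $e/2D^m$ times an integral element, so it is divisible by $d^{K-c}$. Starting from $K=cm$, we reach $v=0$ in at most $m-2$ steps. □

### 4.2 Proof of Theorem 2

First check that $A$ is orthogonal. The series $t_+$ of an admissible string link lies in $\frac1D$ times the integral lattice. Changing $t_+$ by $2D^md^{cm}$ times an integral element does not change $v$ modulo $d^{cm}$. By Lemma 8(3), it also does not change whether $t$ is the logarithm of a string link.

So only finitely many $t_+$ with $t_+|_{M=0}=0$ need to be tested in Lemma 9. For each, compute $v$ and the elements $\lambda_s=u_s^{-1}\nu_s\,\nu_*(u_s)$ through degree $m-1$, where $\nu=\exp t$. By [HL], $t$ comes from a string link exactly when these elements lie in $F/F_{(m)}$. This is checked in a basis of basic commutators. □

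### 4.3 Proof of Theorem 1(1)

Suppose first that $A$ is linearly independent. Take any admissible $T$, for example a pure braid with the required linking numbers and with $U$ trivial. Since $D$ is prime to $d$, Lemma 8(3) lets us change $T$, keeping it admissible, so that $t_+\equiv0\pmod{d^{cm}}$. Then $v\equiv0\pmod{d^{cm}}$, and Lemma 9 applies.

In general, let $I$ be the saturation of the span of those $A_i$ that have square zero. It is an isotropic summand of $H$, orthogonal to every $A_i$. Extend a basis of $I$ by mutually orthogonal duals. This splits the form as that of a connected sum of a manifold $X'$ with $S^2$–bundles over $S^2$, whose fibers form the basis of $I$. By Theorem 6 we may assume that $X$ is this sum.

Each $A_i$ is the sum of a class $A_i'$ in $X'$ and a class in $I$. The non-zero $A_i'$ are orthogonal and have non-zero squares, so they are independent. Their index divides that of $A$, so they can be pulled apart in $X'$. Now tube on disjoint parallel fibers. □

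### 4.4 Proof of Theorem 1(2)

Theorem 1(2) is the case $r=\mathbf A$ of the next proposition. The general case will be needed in Section 6. Let $\rho\colon F\to\mathcal M$ kill the $\mu_\alpha$ and fix the $x_i$.

**Proposition 10.** *There is an $N$, depending only on $m$, such that it and all its multiples have the following property. Let $r\in H\otimes\mathsf{RL}$ have linear part $\mathbf A$, and suppose $\langle r,r\rangle=0$ in $\Lambda$. Then some $T$ is admissible for $NA$ and has $v(T)=0$. If $h_1$ is orthogonal to the other basis elements, one can also arrange that $\rho$ sends the longitude of $L_1$ to $\exp(N\,h_1\cdot r)$.*

*Proof:* Discard trees with more than $m+1$ leaves. Put $D=D(m+1)$, and let $D^2$ divide $N$. Lift $r=\sum h_\alpha\otimes r_\alpha$ to the free Lie ring.

Take the split union of a trivial $U$ with a framed pure braid $L$ having the required linking matrix. Its logarithm is $\frac12\langle M,M\rangle+\epsilon$, where $D\epsilon$ is an integer combination of trees with at least three leaves, all labeled by the $M_\alpha$. In each of these trees choose two leaves, and replace their labels $M_\alpha$ by $M_\alpha+Nr_\alpha$. This turns $\epsilon$ into a series $\epsilon'$. By Lemma 8(3),
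$$t=\tfrac12\langle M,M\rangle+N\langle M,r\rangle+\epsilon'$$
is the logarithm of a string link. Every tree retains a leaf $M_\alpha$, so this string link is admissible for $NA$. The series $\epsilon'$ vanishes to second order at $M=-Nr$. Hence this is the critical point, and $v=-\frac12N^2\langle r,r\rangle=0$.

For the last assertion, take $L_1$ split from the rest of $L$, so that $\epsilon'$ does not involve $M_1$. Apply Lemma 7 to $\rho$, with $\mathfrak b_i=0$ and $\mathfrak b_\alpha=\mathfrak r$. It shows that the longitude of $L_1$ maps to $\exp\sigma(N\,h_1\cdot r)$, where $\sigma$ is a conjugating automorphism determined by the special expansion. The denominators of $\sigma^{-1}$ are bounded in terms of $m$. Also $\sigma^{-1}r$ has linear part $\mathbf A$, and $\langle\sigma^{-1}r,\sigma^{-1}r\rangle=0$. After enlarging $N$, we can therefore run the construction with $N\sigma^{-1}r$ in place of $Nr$. □

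## 5 First and second order obstructions

### 5.1 Characters

For $n\ge0$, a *character mod $n$* is a vector $a\in\mathbb Z^m$ with $\sum a_iA_i\in nH$. We regard it as the functional $Y_i\mapsto a_i$, and we regard Lie elements of degree two as alternating forms:
$$[Y_i,Y_j](a,b)=a_ib_j-a_jb_i .$$
For an alternating form $\xi$ with values in $\mathbb Q$ or in $H\otimes\mathbb Q$, put
$$\Phi_\xi(a,b\,|\,c,d)=2\,\xi(a,b)\cdot\xi(c,d)+\xi(a,c)\cdot\xi(b,d)-\xi(a,d)\cdot\xi(b,c).$$
This is $3\,\xi(a,b)\cdot\xi(c,d)$ minus the Pfaffian of $\xi$ on $(a,b,c,d)$.

**Lemma 11.** *Suppose that $m\ge4$ and that $A$ can be pulled apart. Put $D=D(4)$. There is an alternating form $\beta\colon\mathbb Z^m\times\mathbb Z^m\to\frac1DH$ such that the following hold for every $n\ge0$ and all characters $a,b,c,d$ mod $n$.*

1. *$\beta(a,b)\cdot A_i\in\frac nD\mathbb Z$ for all $i$.*
2. *If for each $i$ either $a_i=b_i=0$ or $c_i=d_i=0$, then $\Phi_\beta(a,b\,|\,c,d)\in\frac n{D^2}\mathbb Z$.*
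3. *There is a homomorphism $\omega\colon H\to\mathbb Z/n$ with $\omega(A_i)=\binom{A_i\cdot A_i}{2}a_ib_i$. If $h_\alpha$ is orthogonal to every $A_i$ with $(a_i,b_i)\ne(0,0)$, then $\beta(a,b)\cdot h_\alpha$ is an integer representing $\omega(h_\alpha)$.*

*Proof:* Take an admissible $T$ with $v(T)=0$. Define $\beta$ by requiring $\langle M,\beta\rangle$ to be the part of $t_1$ that is linear in $M$. Let $\beta'$ be the $M$–gradient of $t_1$ at $M=-\mathbf A$. Then in $\Lambda$ we have
$$0=v_1=t_1|_{M=-\mathbf A},\qquad0=v_2=t_2|_{M=-\mathbf A}-\tfrac12\langle\beta',\beta'\rangle .$$
Every tree of $t_1$ and $t_2$ has a leaf $M_\alpha$, and characters send each coordinate of $\mathbf A$ to a multiple of $n$. In particular $\beta'(a,b)\equiv\beta(a,b)$ modulo $\frac nDH$.

For (1), evaluate $v_1$ by taking the determinant of $a$, $b$ and the $i$th coordinate functional on the three leaves. Modulo $\frac nD\mathbb Z$, only $-\beta(a,b)\cdot A_i$ remains.

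For (2), polarize $\xi\mapsto\Phi_\xi(a,b\,|\,c,d)$. This assigns to a tree $\langle\xi,\xi'\rangle$, with $\xi,\xi'$ brackets of two generators, the number
$$3\,\xi(a,b)\,\xi'(c,d)+3\,\xi(c,d)\,\xi'(a,b)-\det,$$
where $\det$ is the determinant of $a,b,c,d$ on the four leaves. By Laplace expansion this respects the IHX relation. By hypothesis it vanishes on repeating trees. Applying it to $v_2$ gives $\Phi_{\beta'}(a,b\,|\,c,d)\in\frac nD\mathbb Z$, and (2) follows.

For (3), map $\mathcal M$ to the Heisenberg group over $\mathbb Z/n$ by $x_i\mapsto(a_i,b_i,0)$, so that
$$x_i^k\mapsto\big(ka_i,\;kb_i,\;\tbinom k2a_ib_i\big).$$
Precompose with $\phi$. Since $a$ and $b$ are characters, each $\mu_\alpha$ maps to a central element $\zeta_\alpha\in\mathbb Z/n$. Define $\omega(h)=-\sum\zeta_\alpha\,h_\alpha\cdot h$. By admissibility $\lambda_i$ maps to $-\omega(A_i)$, so (F2) gives the stated value of $\omega(A_i)$.

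Since $\lambda_\alpha$ maps to the identity, $\omega(h_\alpha)$ is the image of $\rho(\lambda_\alpha)$. Suppose $h_\alpha$ is as in the statement. Kill the $x_i$ with $a_i=b_i=0$, and work modulo degree $3$. Then Lemma 7 gives $\log\rho(\lambda_\alpha)=h_\alpha\cdot\beta$, which proves the last assertion. □

### 5.2 Example

Let $X=\mathbb{CP}^2\#7\overline{\mathbb{CP}}{}^2$, with line class $h$ and exceptional classes $E_p$ indexed by the points of the Fano plane. Its seven lines $i$ give orthogonal classes $A_i=h-\sum_{p\in i}E_p$ of square $-2$ and index $8$.

The four lines missing a given point define a character mod $2$. Let $a,b,c$ be the characters of three non-collinear points. If $A$ could be pulled apart, Lemma 11(3) would give
$$\sum a_ib_ic_i=\omega\Big(\sum c_iA_i\Big)=0\in\mathbb Z/2 .$$
But exactly one line misses all three points. So $A$ cannot be pulled apart. Ruberman and Starkston [RS] ruled out the Fano arrangement of locally flat *embedded* spheres, using branched covers.

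## 6 Proof of Theorem 3

The proof has an algebraic part and a geometric part. Sections 6.1 and 6.2 encode $P$ by equations $\Phi_\xi=0$ for an alternating form $\xi$. Section 6.3 defines the classes, Section 6.4 turns a solution into disjoint spheres, and Section 6.5 recovers a solution from disjoint spheres.

The form $\xi$ will have two kinds of coordinates. Lemma 11 gives exact equations only on the first kind, and can force odd values only on the second. The guards introduced next pass information between them.

### 6.1 Systems and guards

A *system* is a finite set $V$ together with a finite list $\Omega$ of vectors in $\mathbb Z^V$ that includes the basis vectors $e_v$. Each vector in $\Omega$ will correspond to the meridian of a sphere. We write $v$ also for the $v$th coordinate functional. A quadruple $(a,b\,|\,c,d)$ of integral functionals is *separated* if every vector in $\Omega$ is killed by both $a$ and $b$, or by both $c$ and $d$.

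Consider integer combinations of order $2$ trees labeled multilinearly by $\mathbb Z^V$. Let $\mathcal R$ be the subgroup generated by trees in which two leaves carry the same vector of $\Omega$. Call $\xi\in\bigwedge^2\mathbb Z^V$ *null* if $3\langle\xi,\xi\rangle\in\mathcal R$. The next lemma is the classical 2–Engel argument; see [FK] for its use in link homotopy.

**Lemma 12.** *If $z,z',z'',z+z',z+z''\in\Omega$, then three times any tree with labels $z,z',z'',w$ lies in $\mathcal R$.*

*Proof:* Modulo $\mathcal R$, exchanging $z$ with $z'$ or with $z''$ changes the sign of a tree. So the tree is alternating in $z,z',z''$. Rooted at $w$, the three terms of the Jacobi identity are therefore congruent. □

Suppose the common kernel of two functionals $a,b$ has a basis contained in $\Omega$. To add a *guard* on $(a,b)$, adjoin a set $I=\{i_1,\dots,i_4\}$ of new coordinates. Add to $\Omega$ the vectors $e_i$, $e_i+e_j$ and $e_i+z$, for distinct $i,j\in I$ and $z$ in that basis. Extend the old functionals by zero.

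Each new vector projects to zero or to an old member of $\Omega$, so separated quadruples stay separated. The quadruples $(i,j\,|\,a,b)$ are also separated. Below, $\mathbb Z_{(2)}$ is the ring of rationals with odd denominator.

**Lemma 13.**

1. *If $\xi$ is null in the old system and $\xi(a,b)=0$, then $\xi+e_{i_1}\wedge e_{i_2}+e_{i_3}\wedge e_{i_4}$ is null in the new one.*
2. *Let $\xi$ be a rational alternating form whose restriction $\xi|_I$ has entries in $\mathbb Z_{(2)}$ and is non-degenerate mod $2$. If all $\Phi_\xi(i,j\,|\,a,b)$ vanish, then $\xi(a,b)=0$. If they all lie in $4\mathbb Z_{(2)}$, then $\xi(a,b)\in2\mathbb Z_{(2)}$.*

*Proof:* For (1), the hypothesis lets us write $\xi=\sum z\wedge w_z$, with $z$ running over the chosen basis. Lemma 12 then applies to every new term.

For (2), we have
$$\Phi_\xi(i,j\,|\,a,b)=2\,\xi(a,b)\,\xi(i,j)+\xi(i,a)\,\xi(j,b)-\xi(i,b)\,\xi(j,a).$$
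If the conclusion fails, divide by $2\,\xi(a,b)$. In either case this shows that $\xi|_I$ is congruent mod $2$ to a form of rank at most two. Its Pfaffian is then even, a contradiction. □

### 6.2 Encoding the polynomial

Write the unknowns of $P$ as fractions with a common denominator $1+s_1^2+\dots+s_4^2$, and clear denominators. Then introduce variables for the intermediate sums and products, and homogenize. This gives equations in variables $y_0,\dots,y_l$, each either linear or of the form $y_iy_j=y_0y_k$. The parameter occurs only in the equation $y_1=\tau y_0$.

If $\tau\in\mathcal E_P$, the four squares theorem gives an integer solution with $y_0=1$. Conversely, any rational solution with $y_0\ne0$ shows that $\tau\in\mathcal E_P$.

Start a system with coordinates $o,q_0,\dots,q_l$, together with a block $\{p_1,\dots,p_4\}$ for each quadratic equation. The entry $\xi(o,q_i)$ will stand for $y_i$. Put the following vectors in $\Omega$:

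* the basis vectors, and the sums of two distinct basis vectors that do not lie in a common block;
* for each linear equation $\sum c_iy_i=0$, a basis for the kernel of $\sum c_iq_i$ on the span of the $e_{q_i}$. For $y_1=\tau y_0$, use $e_{q_0}+\tau e_{q_1},e_{q_2},\dots,e_{q_l}$.

In each block, $(p_1,p_2\,|\,p_3,p_4)$ and $(p_1,p_3\,|\,p_4,p_2)$ are separated. If $\Phi_\xi$ vanishes on both, then
$$\xi(p_1,p_2)\,\xi(p_3,p_4)=\xi(p_1,p_3)\,\xi(p_4,p_2).\tag{4}$$
For the block of $y_iy_j=y_0y_k$, assign $y_i,y_j,y_0,y_k$ in order to the four pairs in (4).

Whenever $y_i$ is assigned to $(p,p')$, add guards on $(p,\,p'-q_i)$ and $(p-o,\,q_i)$. The vanishing of $\xi$ on these two pairs says that $\xi(p,p')=\xi(p,q_i)=\xi(o,q_i)$. For each linear equation add a guard on $(o,\sum c_iq_i)$. The kernel bases required for all these guards lie in $\Omega$. Let $V_0$ be the set of coordinates introduced so far.

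Next give each $u\in V_0$ a *twin* coordinate $\bar u$, and add the vectors $e_{\bar u}$, $e_u-e_{\bar u}$ and $e_{\bar u}+e_{\bar w}$ for $u\ne w$. Separated quadruples again stay separated. Finally add guards on $(\bar u,\bar w)$ and $(\bar u,w)$ for all $u\ne w$ in $V_0$. Let $V_1$ consist of the twins and the coordinates of these last guards, and put $V=V_0\sqcup V_1$. The list $\Omega$ has fixed length, and its vectors are affine functions of $\tau$.

Let $\pi\colon\mathbb Q^V\to\mathbb Q^{V_1}$ be the retraction with $\pi e_u=e_{\bar u}$. Call $\eta\in\bigwedge^2\mathbb Z^{V_1}$ a *pattern* if:

* it is supported on pairs of twins and on pairs within one guard;
* $\eta(\bar o,\bar q_0)$ is odd;
* it is non-degenerate mod $2$ on each guard in $V_1$, and on the twins of each guard in $V_0$.

Note that $e_t+e_{t'}\in\Omega$ for every pair $t,t'$ in the support of a pattern.

**Lemma 14.**

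1. *If $\tau\in\mathcal E_P$, there is a $\xi\in\bigwedge^2\mathbb Z^V$ such that $\langle\xi,\xi\rangle\in\mathcal R$ and $\pi\xi$ is a pattern.*
2. *Let $\xi\in\bigwedge^2\mathbb Q^V$ be such that $\pi\xi$ is integral and congruent mod $2$ to a pattern. Suppose that $\Phi_\xi\in4\mathbb Z_{(2)}$ on all separated quadruples, and that $\Phi_\xi=0$ on those whose functionals vanish on $\mathbb Z^{V_1}$. Then $\tau\in\mathcal E_P$.*

*Proof:* For (1), take an integer solution with $y_0=1$. Set $\xi(p,q_i)=y_i$ when $p$ is $o$ or a block coordinate. In the block of $y_iy_j=y_0y_k$, use the assigned values together with $\xi(p_1,p_4)=y_0$ and $\xi(p_2,p_3)=y_k$. Let the other entries be zero.

Before the guards are added, this form is null. Indeed, the terms of $\langle\xi,\xi\rangle$ labeled by the four coordinates of a block cancel by the IHX relation. Every other term has a repeated label or is covered by Lemma 12. Now apply Lemma 13(1) to each guard in turn, giving the twins zero entries, and multiply the result by $3$.

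For (2), $\xi$ agrees with $\pi\xi$ on each guard in $V_1$. By Lemma 13(2), all $\xi(\bar u,\bar w)$ and $\xi(\bar u,w)$ with $u\ne w$ lie in $2\mathbb Z_{(2)}$. Therefore
$$\xi(u,w)\equiv\xi(u+\bar u,\,w+\bar w)=(\pi\xi)(\bar u,\bar w)\pmod{2\mathbb Z_{(2)}}.$$
So $\xi(o,q_0)\ne0$, and every guard in $V_0$ satisfies the hypothesis of Lemma 13(2). On $V_0$ the equations hold exactly. Hence $\xi$ vanishes on all guarded pairs there, and (4) holds. The numbers $y_i=\xi(o,q_i)$ form a rational solution with $y_0\ne0$. □

### 6.3 The classes

Let $m_0$ be the length of $\Omega$, and let $N$ satisfy (2) and Proposition 10 for $m_0$ spheres. In the list $\Omega$, replace $e_u-e_{\bar u}$ by $g_u=(e_u-e_{\bar u})/2N$, and put $g_t=e_t$ for $t\in V_1$. The vectors $g_v$, $v\in V$, form a basis of a lattice $G\supset\mathbb Z^V$. Write the other members of the list as
$$g_j=\sum_v g_{jv}\,g_v\qquad(j\in J).$$
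Index the generators of the free Milnor group $\mathcal M$ by $V\sqcup J$. Identify $\bigwedge^2G$ with the integral Lie elements of degree two in the $Y_v$.

There will be one triple for each of the finitely many patterns $\eta=\sum_{t<t'}\eta_{tt'}\,e_t\wedge e_{t'}$ with $0\le\eta_{tt'}<2N$. Given $\eta$, form a list $\gamma_1,\dots,\gamma_s$ in $\mathcal M$. It contains $x_t$ and $x_t^{-1}$ for each $t\in V_1$, and it contains $\eta_{tt'}$ copies of the three words $x_tx_{t'},\,x_t^{-1},\,x_{t'}^{-1}$ for each $t<t'$. Since $\log(x_tx_{t'})=Y_t+Y_{t'}+\frac12[Y_t,Y_{t'}]$ in $\mathfrak r$,
$$\sum_{k=1}^s\log\gamma_k=\tfrac12\eta .\tag{5}$$
Let $\gamma_{kv}$ be the exponent sum of $x_v$ in $\gamma_k$. A further word $\gamma_0$, with all $\gamma_{0v}=0$, will be chosen later.

Let $n$ be a large and sufficiently divisible multiple of $4N$. The requirements on $n$ will not depend on $\tau$. Let $H$ be the orthogonal sum of:

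* a class $E$ of square $1$;
* a hyperbolic plane with standard basis $f_j,f_j^*$ for each $j\in J$;
* for each $k=0,\dots,s$ and each sign, a plane with basis $S_k^\pm,Q_k^\pm$, where $(S_k^\pm)^2=\pm n$, $S_k^\pm\cdot Q_k^\pm=1$ and $(Q_k^\pm)^2=0$.

Since $n$ is even, this is the form of a connected sum $X$ of $\mathbb{CP}^2$ with copies of $S^2\times S^2$. Put
$$R_k^\pm=S_k^\pm\mp nQ_k^\pm,\qquad K_k=R_k^++R_k^-,\qquad C_v'=\sum_k\gamma_{kv}K_k .$$
Thus $R_k^\pm$ is orthogonal to $S_k^\pm$ and has square $\mp n$, and $K_k^2=0$. Our collection begins with the classes
$$C_j=Nf_j,\qquad C_v=C_v'-N\sum_jg_{jv}f_j,\qquad S_k^\pm,\qquad A_*=\frac n{4N}E-\sum_kR_k^+ .\tag{6}$$
They are orthogonal because $\sum_k\gamma_{kv}=0$. The classes $C_j$ and $C_v$ have square zero. For large $n$ the others do not.

Let $H'$ be the span of $E$ and all $S_k^\pm,Q_k^\pm$. The class $W=4NE-K_0$ has square $16N^2$ and is orthogonal to (6). In $H'\otimes\mathbb Q$, the orthogonal complement of the classes $S_k^\pm,A_*,W,C_v'$ has radical spanned by the $C_v'$. Choose an orthogonal basis $B_1,B_2,\ldots\in H'$ for a complement of this radical. The $B_i$ have non-zero squares.

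The full collection consists of (6) and non-zero multiples of the $B_i$, which will be chosen in Section 6.4 independently of $\tau$. Only the numbers $g_{jv}$ depend on $\tau$, so the collection has the form $A+\tau A'$. A rational class orthogonal to the full collection lies in the span of the $f_j$, the $C_v'$ and $W$. So any two such classes satisfy
$$h\cdot h'=(h\cdot E)(h'\cdot E).\tag{7}$$

### 6.4 From a solution to disjoint spheres

The classes $B_i$ will be handled by the following lemma.

**Lemma 15.** *Let $A_1,\dots,A_m$ be disjoint spheres in $X$. Let $B$ be orthogonal to them, and represented by a sphere that misses those of square zero. After finger moves on the $A_i$, some multiple $\kappa B$ is represented by a sphere that misses all of them. The integer $\kappa>0$ depends only on $m$ and the squares $A_i\cdot A_i$.*

*Proof:* Arrange that the group $\Gamma$ of the complement is a quotient of the free Milnor group. Let $\Gamma_i$ be the normal closure of the meridian $x_i$. A parallel copy of $A_i$ shows that $x_i^{A_i\cdot A_i}\in[\Gamma,\Gamma_i]$. So the quotients of the series $\Gamma_i\supset[\Gamma,\Gamma_i]\supset\cdots$ are annihilated by $A_i\cdot A_i$. There are at most $m$ of them, each with at most $m^m$ generators. Hence the subgroup $K$ generated by the $\Gamma_i$ with $A_i\cdot A_i\ne0$ is finite. Its order divides a number depending only on $m$ and the squares.

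Tube the sphere $B$ to itself along the spheres of non-zero square, to obtain a surface in the full complement. The class of this surface in $H_2(\Gamma)$ dies in $H_2(\Gamma/K)$, because $\Gamma/K$ is the group of the complement of the spheres of square zero. By the Lyndon–Hochschild–Serre spectral sequence, the class is annihilated by $|K|^2$. Hopf's exact sequence then shows that $|K|^2$ times the surface is homologous to a sphere in the complement. □

Now let $\tau\in\mathcal E_P$, and take $\xi$ from Lemma 14(1). Use the triple whose pattern satisfies $\eta\equiv-\pi\xi\pmod{2N}$. Since $e_u-\pi e_u=2Ng_u$,
$$\xi+\eta\in2N{\textstyle\bigwedge^2}G .\tag{8}$$

**Step (i): the summand spanned by $E,f_j,f_j^*$.** Put $\ell_j=Y_j-\sum_vg_{jv}Y_v$. Setting these elements to zero turns the repeating trees into the subgroup defined by the list $(g_v,g_j)$, which contains $\mathcal R$. So in $\Lambda$ we have $\langle\xi,\xi\rangle=\sum\langle\ell_j,\rho_j\rangle$, with $\rho_j\in\mathsf{RL}$ of degree three. The element
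$$r=\sum f_j\otimes\ell_j+2E\otimes\xi-2\sum f_j^*\otimes\rho_j$$
therefore satisfies $\langle r,r\rangle=0$.

Apply Proposition 10 to this summand, with $h_1=E$. Step (ii) of Section 3 gives a link $\hat U\cup\hat L$ for which $\hat U$ bounds disjoint disks in $\Delta$, and disjoint disks $\mathcal D$ in $B^4$. After finger moves, $\pi_1(B^4\smallsetminus\mathcal D)$ is a quotient of $\mathcal M$. The attaching circle of the handle $E$ represents $w=\exp(2N\xi)$ in this group.

**Step (ii): the classes (6).** By (5) and the Baker–Campbell–Hausdorff formula,
$$\log\big(w^{n/4N}\gamma_1^n\cdots\gamma_s^n\big)=\tfrac n2(\xi+\eta)+n^2\epsilon,$$
where the denominators of $\epsilon$ are bounded in terms of $m_0$. For sufficiently divisible $n$, (8) shows that the right side lies in $nN\cdot\mathsf{RL}$. By (2) there is a $\gamma_0\in[\mathcal M,\mathcal M]$ with
$$w^{n/4N}\gamma_1^n\cdots\gamma_s^n\gamma_0^n=1 .\tag{9}$$

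Represent $\gamma_0,\dots,\gamma_s$ by disjoint knots in $S^3\smallsetminus(\hat U\cup\hat L)$ that have zero linking numbers with each other and with $\hat L$. Replace each knot by two $0$–framed untwisted parallel copies. Give these copies small meridians with framings $n$ and $-n$, and attach 2–handles along all the new curves. The parallel copies carry the classes $Q_k^\pm$, and the meridians carry $S_k^\pm$.

On the boundary this performs $\mp1/n$ surgeries on parallel curves, which cancel inside a solid torus. So the pair $(\Sigma,\hat U)$ is unchanged, and we can glue on $\Delta$ with its disks as before. By Theorem 6 we may work in the resulting manifold, which has form $H$. Linking numbers show that the spheres through $\hat U$ now represent the $C_j$ and $C_v$. The small meridians bound standard disks in $B^4$, which give disjoint spheres $S_k^\pm$ missing all of these.

In the complement of all these spheres, the attaching circle of $Q_k^+$ represents $\gamma_k\mu$, where $\mu$ is a meridian of $S_k^+$. A parallel core of the handle $S_k^+$ has boundary $\mu^n$. So $\gamma_k^n$ bounds a disk in the complement that runs over the handles as $nQ_k^+-S_k^+=-R_k^+$. Likewise $w$ bounds the core of $E$. A null-homotopy of (9) in $B^4$ completes these disks to a sphere in the complement representing $A_*$.

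**Step (iii): the classes $B_i$.** The classes
$$S_k^\pm,\qquad A_*,\qquad Q_0^+-Q_0^-,\qquad Q_k^\pm\ \ (k\ge1)$$
span the orthogonal complement of $W$ in $H'\otimes\mathbb Q$. Each is represented by a sphere missing the $C_j$ and the $C_u$ with $u\in V_0$. For the third class, use the annulus between the two parallel curves. For the last, note that $\gamma_k$ is a word in the $x_t$ with $t\in V_1$. So a fixed multiple of each $B_i$ has such a representative.

If $\gamma_k=x_t$, then $Q_k^+$ is represented by a sphere that meets $C_t$ once and misses the other spheres $C$. Tubing into copies of these dual spheres removes all intersections of our representative with the $C_t$. Its class is unchanged because $B_i\cdot C_t=0$. It now misses every sphere of square zero.

Apply Lemma 15 to the $B_i$ one at a time. The resulting multiples depend on neither $\tau$ nor $\xi$, and we use them to complete the collection. It has then been pulled apart.

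### 6.5 From disjoint spheres to a solution

Suppose the collection for some pattern $\eta$ can be pulled apart, and take $\beta$ from Lemma 11.

A functional $a\in\operatorname{Hom}(G,\mathbb Z)$ defines a vector $\tilde a$ indexed by the collection. Its values are $a(g_j)$ on $C_j$, $a(g_v)$ on $C_v$, $-a(\gamma_k)$ on $S_k^\pm$, and zero on the other classes. Here $a(\gamma_k)=\sum_v\gamma_{kv}\,a(g_v)$. The corresponding combination of classes is
$$n\sum_ka(\gamma_k)\,(Q_k^--Q_k^+).$$
So $\tilde a$ is a character mod $n$, and it is a character mod $0$ if $a$ vanishes on $\mathbb Z^{V_1}$. Define $\xi\in\bigwedge^2\mathbb Q^V$ by
$$2N\,\xi(a,b)=E\cdot\beta(\tilde a,\tilde b).$$
We check the three hypotheses of Lemma 14(2).

*Parity.* In Lemma 11(3) we have $\omega(A_*)=0$ and $\omega(R_k^+)=\omega(S_k^+)=\frac n2\,a(\gamma_k)\,b(\gamma_k)$. Hence $2N\xi(a,b)$ is an integer satisfying
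$$\frac n{4N}\cdot2N\xi(a,b)\equiv\frac n2\sum_ka(\gamma_k)\,b(\gamma_k)\equiv\frac n2\,\eta(a,b)\pmod n .$$
The second congruence follows from the definition of the words $\gamma_k$. So $\xi\in\bigwedge^2G$ and $\xi\equiv\eta\pmod2$. Since $\pi G=\mathbb Z^{V_1}$, the form $\pi\xi$ is integral and congruent to $\eta$ mod $2$.

*Congruences.* Take a separated quadruple, and multiply its functionals by $2N$ to make them integral on $G$. The associated characters satisfy the hypothesis of Lemma 11(2), because the $g_j$, the $g_v$ and the abelianized $\gamma_k$ are all multiples of vectors in $\Omega$.

Let $h,h'\in\frac1DH$ be values of $\beta$ on pairs of these characters. By Lemma 11(1), their products with $Nf_j$ and $S_k^\pm$ lie in $\frac nD\mathbb Z$. So their coefficients of $f_j^*$ and $Q_k^\pm$ lie in $\frac n{ND}\mathbb Z$. It follows that (7) holds modulo $\frac n{ND^2}\mathbb Z$. On the original quadruple, Lemma 11(2) now gives
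$$(2N)^6\,\Phi_\xi\in\frac n{ND^2}\mathbb Z .$$
The constant $D=D(4)$ is absolute, so $\Phi_\xi\in4\mathbb Z$ when $n$ is sufficiently divisible.

*Exact equations.* If the functionals vanish on $\mathbb Z^{V_1}$, use Lemma 11 with modulus $0$. Then $h$ and $h'$ are orthogonal to the full collection, so (7) holds exactly, and $\Phi_\xi=0$.

Lemma 14(2) gives $\tau\in\mathcal E_P$. This completes the proof of Theorem 3. □
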